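\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[T1]{fontenc}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A shape theorem for linearly reinforced random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A shape theorem is proved for the linearly edge-reinforced random walk and for the vertex-reinforced jump process on $\Z^d$, $d\ge2$. For every value of the initial weight, one of two alternatives holds almost surely. Either the range after $n$ steps, divided by $\log n$, converges to a deterministic convex body, or its radius grows faster than $\log n$. The first alternative holds throughout the exponentially localized phase, and the body depends continuously on the weight. At strong reinforcement, the rescaled shape of the edge-reinforced walk converges to the limit shape of the Eden model. The shape of the planar jump process is computed to second order in terms of the log-gamma polymer.
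\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and $a>0$. We consider two nearest-neighbour walks $(X_n;n\ge0)$ on $\Z^d$, both started at $0$.
\begin{itemize}
\item[(E)] The \emph{linearly edge-reinforced random walk} of Coppersmith and Diaconis. It chooses an edge at its current position with probability proportional to $a$ plus the number of earlier crossings of this edge, in either direction.
\item[(V)] The sequence of sites visited by the \emph{vertex-reinforced jump process}. This continuous-time process jumps to a neighbour $y$ at rate $a(1+t_y)$, where $t_y$ is the time it has already spent at $y$.
\end{itemize}
The \emph{local times} and the \emph{range} are
\[
\ell_n(x):=\#\{0\le k\le n;\ X_k=x\},\qquad R_n:=\{X_0,\dots,X_n\}.
\]

Both walks are mixtures of reversible Markov chains. For small $a$ the conductances of these chains decay exponentially. This was proved by Sabot and Tarr\`es \cite{ST}, using estimates of Disertori and Spencer \cite{DS}, and by Angel, Crawford and Kozma \cite{ACK}. For $d\ge3$ and large $a$ the walks are transient \cite{ST,DST}.

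Exponential decay confines $R_n$ to a ball of radius $C\log n$. Bounds of this kind were derived by Merkl and Rolles \cite{MR} on ladders and by Disertori, Merkl and Rolles \cite{DMR} on strips. In dimension one the exact constant is known, from Davis and Volkov \cite{DV} for the jump process and from Takei \cite{Tak} for the edge-reinforced walk on the half-line. The goal of this paper is to determine the asymptotic size and shape of the range for $d\ge2$. To our knowledge, even the convergence of $\max_{k\le n}|X_k|/\log n$ was not known in these dimensions for any value of $a$.

\begin{theorem}\label{main}
In either model and for every $a>0$, there is a deterministic semi-norm $\alpha=\alpha_a$ on $\R^d$, given in (\ref{defalpha}), which is either a norm or identically zero and has the following properties.

(i) Suppose that $\alpha$ is a norm and let $K_a:=\{x\in\R^d;\ 2\alpha(x)\le1\}$. Then a.s., for every $\eps\in(0,1)$ and all large $n$,
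\begin{equation}\label{shape}
\big((1-\eps)(\log n)K_a\big)\cap\Z^d\ \subset\ R_n\ \subset\ (1+\eps)(\log n)K_a.
\end{equation}
Moreover, a.s.,
\begin{equation}\label{profile}
\lim_{n\to\infty}\ \sup_{x\in\Z^d}\left|\frac{\log(1+\ell_n(x))}{\log n}-\Big(1-\frac{2\alpha(x)}{\log n}\Big)^+\right|=0.
\end{equation}

(ii) If $\alpha=0$, then $\max_{k\le n}|X_k|/\log n\to\infty$ a.s.

(iii) The map $(a,x)\mapsto\alpha_a(x)$ is continuous on $(0,\infty)\times\R^d$, and $\alpha_a$ is a norm for all small $a$.
\end{theorem}

In case (i) it follows that $|R_n|/(\log n)^d$ converges a.s.\ to the volume of $K_a$, and that $\max_{k\le n}|X_k|/\log n$ converges a.s.\ to $\max_{x\in K_a}|x|$. By (iii), the weights for which (i) applies form an open set, on which $K_a$ varies continuously. When $a$ approaches a boundary point of this set in $(0,\infty)$, the body $K_a$ eventually contains any given ball.

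Case (i) occurs exactly when the conductances decay exponentially (Corollary \ref{equiv}). It therefore covers every weight for which exponential localization is available. For the plane, see also the recent work \cite{WZ}, which is not used here. We do not address whether case (i) covers all the recurrent weights.

The shape is identified at strong reinforcement. In model (E), $(2/a)K_a$ converges as $a\to0$, with an error $O(a)$, to the limit shape of first-passage percolation with exponential weights (Proposition \ref{eden}). In model (V) with $d=2$, we compute $\alpha_a$ up to an error $o(1)$ (Proposition \ref{loggamma}).

Shape theorems for the range of a self-interacting walk are known in few cases. A recent one for excited walks, and an account of the others, can be found in \cite{Ngu}. For the corresponding conjecture on the once-reinforced walk, see \cite{Koz}.

The proof uses the random Schr\"odinger operator of Sabot, Tarr\`es and Zeng \cite{STZ,SZ}. The norm $\alpha$ is the Lyapunov exponent of its Green function. It is constructed by the subadditive method of Sznitman \cite{Szn} and Zerner \cite{Zer}. Here the operator is not the generator of a walk killed by an independent potential, and its Green function is unbounded. After normalization by its diagonal, the Green function still defines a stationary random pseudo-metric. An exact identity expresses the hitting probabilities of the walk in terms of this pseudo-metric.

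Continuity and the second-order expansion require lower bounds on $\alpha$ which lose nothing in the exponent. They are obtained from a finite-volume criterion of the type introduced in \cite{ASFH}. We apply it to blocks shaped like the balls of the norm, as in \cite{CI}, and with a fractional power that tends to zero, as in \cite{CV}. An analogy between the jump process and directed polymers was exploited in the transient phase in \cite{BLPS}.

The intermediate results are stated in section 2. They are proved in section 3, together with Theorem \ref{main}. Section 4 treats the two limits at strong reinforcement.

{\bf Notations.}
We write $|x|$ for the $\ell^1$ norm, $x\sim y$ for neighbours and $\Lambda_r:=[-r,r]^d\cap\Z^d$. For $B\subset\Z^d$, $|B|$ is its cardinality, $\partial B$ is the set of sites outside $B$ with a neighbour in $B$, and $B^+:=B\cup\partial B$. A path $\sigma=(\sigma_0,\dots,\sigma_k)$ has nearest-neighbour steps, and $|\sigma|:=k$. Gamma variables have scale $1$. The constants $c,C$ are deterministic, while $M$ is random and a.s.\ finite. All may change from line to line.

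\section{Main Results}

We first recall the representation of the walks. Let the edge weights $W_e$ be independent Gamma$(a)$ variables in model (E), and let $W_e=a$ in model (V). Put $W_{xy}=0$ if $x\not\sim y$, and $W_x:=\sum_yW_{xy}$. For $\beta\in(0,\infty)^{\Z^d}$ and a finite set $U$, define
\[
H_U(x,y):=2\beta_x\mathbf 1_{x=y}-W_{xy},\qquad \eta_U(x):=\sum_{z\notin U}W_{xz},\qquad x,y\in U.
\]
For an arbitrary $U\subset\Z^d$, define the \emph{Green function} by a sum over the paths from $x$ to $y$ that stay in $U$:
\[
G_U(x,y):=\sum_\sigma w(\sigma),\qquad
w(\sigma):=\prod_{i=1}^{|\sigma|}W_{\sigma_{i-1}\sigma_i}\prod_{i=0}^{|\sigma|}\frac1{2\beta_{\sigma_i}}.
\]
It is symmetric and increases with $U$. We write $G:=G_{\Z^d}$. If $U$ is finite and $H_U$ is positive definite, then $G_U=H_U^{-1}$. In this case, let
\[
\psi_U(x):=\sum_{y\in U}G_U(x,y)\eta_U(y).
\]

The following facts are taken from \cite[Proposition 1, Theorem 1, sections 2.4, 2.5 and 5]{SZ}. For the density see also \cite{LW}. There is a random potential $\beta$ such that:

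(F1) Given $W$, for every finite $U$ the vector $\beta_U$ has the density
\begin{equation}\label{density}
\mathbf 1_{H_U>0}\Big(\frac2\pi\Big)^{|U|/2}\,
\frac{\exp\big(-\frac12\langle1,H_U1\rangle-\frac12\langle\eta_U,H_U^{-1}\eta_U\rangle+\langle\eta_U,1\rangle\big)}{\sqrt{\det H_U}}.
\end{equation}
In particular $\EE[2\beta_x\mid W]=1+W_x$.

(F2) Given $W$, the restrictions of $\beta$ to two sets at distance at least $2$ are independent.

(F3) A.s., $G$ is finite and the limits $\psi(x):=\lim_r\psi_{\Lambda_r}(x)$ exist. They are limits of non-negative martingales of mean one. Let $\gamma$ be an independent Gamma$(1/2)$ variable and set
\[
h(x):=G(0,x)+\frac{\psi(0)\psi(x)}{2\gamma},\qquad c_{xy}:=W_{xy}h(x)h(y),\qquad c_x:=\sum_yc_{xy}.
\]
The law of the Markov chain with transition probabilities $c_{xy}/c_x$ started at $0$, averaged over $(W,\beta,\gamma)$, is the law of $(X_n)$.

From now on $(X_n)$ is realized in this way. Let $\F_U$ be the $\sigma$-field generated by $\beta_U$ and by the weights of the edges that meet $U$. By (F1) and (F2),
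\begin{equation}\label{indep}
\F_U\text{ and }\F_{U'}\text{ are independent whenever }U\text{ and }U'\text{ are at distance at least }2.
\end{equation}
The law of $(W,\beta)$ is invariant under the symmetries of the lattice. By (\ref{indep}), it is ergodic under every non-zero translation.

For a connected set $U$ and $x,y\in U$, define
\[
D_U(x,y):=-\log\frac{G_U(x,y)}{\sqrt{G_U(x,x)G_U(y,y)}},\qquad D:=D_{\Z^d}.
\]

\begin{theorem}[Lyapunov exponents]\label{lyap}
There is a deterministic semi-norm $\alpha$ on $\R^d$, either a norm or identically zero, such that
\begin{equation}\label{defalpha}
\alpha(x)=\lim_{n\to\infty}\frac1n\EE D(0,nx)=\inf_{n\ge1}\frac1n\EE D(0,nx),\qquad x\in\Z^d.
\end{equation}
A.s., both $D(0,x)$ and $-\log G(0,x)$ are equal to $\alpha(x)+o(|x|)$ as $|x|\to\infty$.
\end{theorem}

The next theorem is more precise than (\ref{shape}) and (\ref{profile}). It places the range between two balls of $D$ whose radii are $\frac12\log n+O(\log\log n)$.

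\begin{theorem}[Local times]\label{local}
Suppose that $\alpha$ is a norm. There is a constant $C$ such that a.s., for all large $n$ and all $x\in\Z^d$,
\[
(\log n)^{-C}\,n\,e^{-2D(0,x)}-1\ \le\ \ell_n(x)\ \le\ (\log n)^{C}\,n\,e^{-2D(0,x)}.
\]
\end{theorem}

Four lemmas will be needed. The first is a fractional moment bound in the manner of Aizenman and Molchanov \cite{AM}. Such bounds were applied to this operator by Collevecchio and Zeng \cite{CZ}. Let
\[
\kappa:=\int_0^\infty\zeta^{-1/4}\,\frac{e^{-\zeta/2}}{\sqrt{2\pi\zeta}}\,d\zeta\in(1,\infty).
\]

\begin{lemma}\label{moment}
For all $x,y\in\Z^d$,
\begin{align}
&\EE\big[G(y,y)^{1/4}\mid W,(\beta_z)_{z\ne y}\big]\le\kappa,\label{diag}\\
&\EE\big[G(x,y)^{1/4}\mid W\big]\le\sum_\sigma\kappa^{|\sigma|+1}\prod_{e\in\sigma}W_e^{1/4},\label{saw}
\end{align}
where the sum is over the self-avoiding paths from $x$ to $y$.
\end{lemma}

\begin{lemma}\label{metric}
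A.s., $D$ and $D_{\Lambda_r}$ are pseudo-metrics, and $D_{\Lambda_r}$ decreases to $D$ as $r\to\infty$. For neighbours $x,y\in\Lambda_r$,
\[
D_{\Lambda_r}(x,y)\le t_{xy}:=\log\frac{2\sqrt{\beta_x\beta_y}}{W_{xy}}.
\]
There are $\delta>0$ and $C$, locally uniform in $a$, such that $\EE e^{\delta t_{xy}}\le C$.
\end{lemma}

The third lemma connects $D$ with the walk. Let $\bar c_{xy}:=W_{xy}G(0,x)G(0,y)$ and $\bar c_x:=\sum_y\bar c_{xy}$, so that $\bar c_{xy}\le c_{xy}$. Denote by $\bar P_x$ the law of the chain with conductances $\bar c$ started at $x$, and let $\tau_y:=\inf\{n\ge1;X_n=y\}$. A related computation of escape probabilities appears in \cite[Proposition 2]{SZ}.

\begin{lemma}\label{escape}
A.s., the chain with conductances $\bar c$ is recurrent and, for $x\ne0$,
\[
\bar c_x=2\beta_xG(0,x)^2,\qquad \bar c_0\,\bar P_0(\tau_x<\tau_0)=\frac{G(0,0)}{e^{2D(0,x)}-1}.
\]
\end{lemma}

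Formula (\ref{defalpha}) and lemma \ref{metric} bound $\alpha$ from above by finite-volume quantities. The last lemma bounds it from below.

\begin{lemma}\label{criterion}
Let $m\ge1$ be an integer, $Q:=\{0,\dots,m-1\}^d$, $B\supset Q$ a finite set and $0<s\le1/8$. Define
\[
\cN:=\{z\in m\Z^d;\ (z+Q)\cap\partial(B^+)\ne\emptyset\},\qquad Y:=\sum_{x\in Q}W_x\psi_B(x),
\]
and assume that
\[
\theta:=|\cN|\,(\kappa|\partial B|)^{4s}\,\EE Y^s<1.
\]
Let $N$ be a norm and let $r$ be its maximum on $B^+\cup\cN$. Then $\EE(W_0G(0,v))^s\le C\theta^{N(v)/r}$ for all $v\in\Z^d$, with $C$ independent of $v$, and
\begin{equation}\label{lower}
\alpha\ \ge\ \frac{\log(1/\theta)}{sr}\,N.
\end{equation}
\end{lemma}

\begin{cor}\label{equiv}
The following are equivalent.

(a) $\alpha$ is a norm.

(b) $\limsup_{|x|\to\infty}|x|^{-1}\log c_x<0$ a.s.

(c) There are $s,c,C>0$ such that $\EE G(0,x)^s\le Ce^{-c|x|}$ for all $x$.

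When they hold, $\log c_x=-2\alpha(x)+o(|x|)$ a.s.
\end{cor}

\section{Proofs}

\textbf{Proof of lemma \ref{moment}}

Let $U\ni y$ be finite, let $U':=U\setminus\{y\}$, and condition on $W$ and $\beta_{U'}$. By the Schur complement formula, $\zeta:=1/G_U(y,y)$ equals $2\beta_y$ minus a constant, and $H_U>0$ if and only if $\zeta>0$. Moreover,
\[
\det H_U=\zeta\det H_{U'},\qquad\langle1,H_U1\rangle=\zeta+b_1,\qquad\langle\eta_U,H_U^{-1}\eta_U\rangle=b_2+b_3^2/\zeta,
\]
where $b_1,b_2,b_3$ do not depend on $\beta_y$. By (\ref{density}), the conditional density of $\zeta$ is proportional to $\zeta^{-1/2}e^{-\zeta/2}e^{-b_3^2/(2\zeta)}$. The last factor is non-decreasing and $\zeta^{-1/4}$ is decreasing. Hence the conditional mean of $\zeta^{-1/4}$ is at most $\kappa$.

Let $\A$ be an event determined by $W$ and finitely many $\beta_z$, $z\ne y$. We have shown that $\EE[G_U(y,y)^{1/4}\mathbf 1_\A]\le\kappa\PP(\A)$ for all large $U$. By monotone convergence the same holds for $G$. These events form a generating algebra, so (\ref{diag}) follows.

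Cut a path from $x$ to $y$ at its last visit to $x$, then at its last visit to the next site, and so on. This gives
\[
G(x,y)=\sum_\sigma\prod_{e\in\sigma}W_e\prod_{i=0}^{|\sigma|}G_{U_i}(\sigma_i,\sigma_i),\qquad U_i:=\Z^d\setminus\{\sigma_0,\dots,\sigma_{i-1}\},
\]
where $\sigma$ is self-avoiding. The factor of index $i$ is at most $G(\sigma_i,\sigma_i)$, and the factors of larger index do not depend on $\beta_{\sigma_i}$. To obtain (\ref{saw}), use the subadditivity of $t\mapsto t^{1/4}$ and apply (\ref{diag}) at $\sigma_0,\sigma_1,\dots$ in this order.
\qed

We record a consequence. The variables $G(x,x)$, $\beta_x$, $W_x$ and $\psi(x)$ have moments of order $1/4$ that are bounded in $x$. The Borel--Cantelli lemma gives the first of the following bounds, and the path of length zero gives the second. A.s., for all $x$,
\begin{equation}\label{tempered}
G(x,x)+2\beta_x+W_x+\psi(x)\le M(1+|x|)^{4d+4},\qquad 2\beta_xG(x,x)\ge1.
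\end{equation}
The same moment bounds show that $\log G(x,x)$ and $\log\beta_x$ are integrable.

\textbf{Proof of lemma \ref{metric}}

Let $U=\Lambda_r$ or $U=\Z^d$. Put $q_U(x,y):=2\beta_y\sum_\sigma w(\sigma)$, where the sum is over the paths in $U$ from $x$ to $y$ that visit $y$ only at their end. By cutting at the first visit to $y$,
\begin{equation}\label{cut}
\sum_{\sigma:\,x\to z\text{ in }U,\ \sigma\text{ visits }y}w(\sigma)=q_U(x,y)\,G_U(y,z).
\end{equation}
Taking $z=y$ shows that $q_U(x,y)=G_U(x,y)/G_U(y,y)$. Therefore
\begin{equation}\label{qq}
e^{-2D_U(x,y)}=q_U(x,y)\,q_U(y,x),
\end{equation}
and the right side increases with $U$.

By (\ref{cut}), $G_U(x,z)\ge G_U(x,y)G_U(y,z)/G_U(y,y)$. This is the triangle inequality for $D_U$. Since $G_{\Lambda_r}$ is positive definite, $D_{\Lambda_r}\ge0$, and hence $D\ge0$. For $x\sim y$, the path of length one gives $q_U(x,y)\ge W_{xy}/(2\beta_x)$, so $D_U(x,y)\le t_{xy}$.

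Finally, $e^{t_{xy}}\le(\beta_x+\beta_y)/W_{xy}$. The mean of $\beta_x$ is finite, and so is that of $W_{xy}^{-2\delta}$ when $2\delta<a$. The last assertion follows from the Cauchy--Schwarz inequality.
\qed

\textbf{Proof of theorem \ref{lyap}}

Let $x\in\Z^d\setminus\{0\}$. By lemma \ref{metric} and Kingman's theorem, $D(0,nx)/n$ converges a.s.\ and in $L^1$ to the constant $\alpha(x)$ of (\ref{defalpha}). Stationarity and the triangle inequality give $\alpha(x+y)\le\alpha(x)+\alpha(y)$ and $\alpha(kx)=|k|\alpha(x)$ for $k\in\Z$. Also $\alpha(x)\le C|x|$, with $C$ locally uniform in $a$. So $\alpha$ extends to a semi-norm on $\R^d$. Its kernel is a subspace invariant under permutations and sign changes of the coordinates. It is therefore $\{0\}$ or $\R^d$.

Join $x$ to $y$ by a path of length $|x-y|$. By (\ref{indep}), the variables $t_e$ attached to every third edge of this path are independent. H\"older's inequality gives $\EE e^{\delta D(x,y)/3}\le C^{|x-y|}$. By Markov's inequality and the Borel--Cantelli lemma, a.s.\ for all large $n$,
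\begin{equation}\label{lip}
D(x,y)\le C(|x-y|+\log n)\qquad\text{for all }x,y\in\Lambda_n.
\end{equation}

Fix an integer $m\ge1$. For large $|x|$, let $k:=\lfloor|x|/m\rfloor$ and let $z$ be a lattice point nearest to $x/k$. Then $|z|\le2m+d$ and $|x-kz|\le d|x|/m$. By (\ref{lip}),
\[
|D(0,x)-\alpha(x)|\le|D(0,kz)-k\alpha(z)|+C|x|/m+C\log|x|.
\]
Only finitely many $z$ occur, so the first term on the right is $o(|x|)$. Letting $m\to\infty$ proves the claim for $D$. By (\ref{tempered}), $D(0,x)+\log G(0,x)=O(\log|x|)$, which proves it for $G$.
\qed

By stationarity, $\EE D(0,v)=\EE\log G(0,0)-\EE\log G(0,v)$. Hence we also have
\begin{equation}\label{meanlog}
\alpha(x)=-\lim_{n\to\infty}\frac1n\EE\log G(0,nx),\qquad x\in\Z^d.
\end{equation}

\textbf{Proof of lemma \ref{escape}}

Let $x\ne0$. Splitting off the first step of a path gives $2\beta_xG(x,0)=\sum_yW_{xy}G(y,0)$. Hence $\bar c_x=2\beta_xG(0,x)^2$, and the chain steps from $x$ to $y$ with probability $W_{xy}G(0,y)/(2\beta_xG(0,x))$.

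Let $\sigma$ be a path from $x$ to $y$ that does not visit $0$ before its end. The probability that the chain follows $\sigma$ is a telescoping product, equal to
\[
2\beta_y\,w(\sigma)\,G(0,y)/G(0,x).
\]
Summing over these paths with $y=0$ gives $\bar P_x(\tau_0<\infty)=q_{\Z^d}(x,0)G(0,0)/G(0,x)=1$. So the chain is recurrent.

Summing with $y=x$ gives the expected number of visits to $x$ before $\tau_0$. By (\ref{cut}),
\[
\frac1{\bar P_x(\tau_0<\tau_x)}=2\beta_xG_{\Z^d\setminus\{0\}}(x,x)
=2\beta_x\Big(G(x,x)-\frac{G(0,x)^2}{G(0,0)}\Big)=\bar c_x\,\frac{e^{2D(0,x)}-1}{G(0,0)}.
\]
By reversibility, $\bar c_0\bar P_0(\tau_x<\tau_0)=\bar c_x\bar P_x(\tau_0<\tau_x)$. This completes the proof.
\qed

\textbf{Proof of theorem \ref{local}}

By theorem \ref{lyap} and (\ref{tempered}), a.s.,
\[
\psi_{\Lambda_r}(0)\le\sum_{y\in\Lambda_r\setminus\Lambda_{r-1}}G(0,y)W_y\longrightarrow0.
\]
So $\psi(0)=0$ and $c=\bar c$. By lemma \ref{escape},
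\begin{equation}\label{decay}
\log c_x=-2\alpha(x)+o(|x|).
\end{equation}
In particular the chain is positive recurrent.

Fix an environment in which these statements and (\ref{tempered}) hold. The excursions of the chain from $0$ are then i.i.d. Let $\rho_j$ be the time of the $j$-th return to $0$, and let $S_k(x)$ be the number of visits to $x$ at times less than $\rho_{2^k}$.

For $x\ne0$, let $p_x$ be the probability that an excursion visits $x$. The mean number of visits to $x$ during an excursion is $c_x/c_0$. By lemma \ref{escape}, $c_x=2\beta_xG(x,x)G(0,0)e^{-2D(0,x)}$. The same lemma and (\ref{tempered}) give
\begin{equation}\label{px}
M^{-1}e^{-2D(0,x)}\le p_x\le c_x/c_0\le M(1+|x|)^Ce^{-2D(0,x)}.
\end{equation}
By (\ref{decay}) there is a constant $A$ such that $\sum_{|x|>Ak}c_x/c_0\le4^{-k}$ for large $k$. We have the following three estimates.
\begin{itemize}
\item The probability that $S_k(x)>0$ for some $|x|>Ak$ is at most $2^{-k}$.
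\item By Markov's inequality, $S_k(x)>k^{d+2}2^kc_x/c_0$ has probability at most $k^{-d-2}$.
\item $S_k(x)$ dominates a binomial variable with parameters $2^k$ and $p_x$. If $2^kp_x\ge k$, Chernoff's bound shows that $S_k(x)<2^{k-1}p_x$ has probability at most $e^{-k/8}$.
\end{itemize}
Sum the last two estimates over $0<|x|\le Ak$ and apply the Borel--Cantelli lemma. Together with (\ref{px}), this shows that a.s., for all large $k$ and all $x$,
\begin{equation}\label{dyadic}
k^{-2}\,2^ke^{-2D(0,x)}-1\le S_k(x)\le k^C\,2^ke^{-2D(0,x)}.
\end{equation}
Indeed, the left side is negative for large $k$ whenever $2^kp_x<k$, and this includes all $|x|>Ak$. The case $x=0$ is immediate, since $S_k(0)=2^k$.

Given $n$, choose $k$ such that $\rho_{2^k}\le n<\rho_{2^{k+1}}$. Then $S_k(x)\le\ell_n(x)\le S_{k+1}(x)$. By the law of large numbers, $2^k/n$ stays between two positive constants that depend on the environment. The theorem now follows from (\ref{dyadic}).
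\qed

\textbf{Proof of lemma \ref{criterion}}

Since $D\ge0$, we have $G(x,y)\le\sqrt{G(x,x)G(y,y)}$. By (\ref{diag}),
\begin{equation}\label{offdiag}
\EE[G(x,y)^{1/4}\mid W]\le\kappa\qquad\text{for all }x,y.
\end{equation}
Fix $v$. For $z\in m\Z^d$, let
\[
F_z:=\sum_{x\in z+Q}W_xG(x,v),\qquad f(z):=\EE F_z^s.
\]
By (\ref{offdiag}), $f(z)$ is bounded uniformly in $z$ and $v$.

Put $O:=\Z^d\setminus B^+$ and suppose that $v\in O$. Cut a path from $x\in Q$ to $v$ at its first exit from $B$ and at its last exit from $B^+$. This gives
\[
G(x,v)=\sum_{y\in B}\ \sum_{y',u'\in\partial B}\ \sum_{u\in\partial(B^+)}G_B(x,y)\,W_{yy'}\,G(y',u')\,W_{u'u}\,G_O(u,v).
\]
Consequently,
\[
F_0\le Y\cdot\max_{y\in\partial B}G(y,y)\cdot Y',\qquad Y':=\sum_{u\in\partial(B^+)}W_uG_O(u,v).
\]
Neither $Y$ nor $Y'$ depends on $\beta_{\partial B}$. By Jensen's inequality and (\ref{diag}),
\[
\EE\Big[\max_{y\in\partial B}G(y,y)^s\ \Big|\ W,(\beta_z)_{z\notin\partial B}\Big]\le(\kappa|\partial B|)^{4s}.
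\]
Moreover $Y$ is $\F_B$-measurable and $Y'$ is $\F_O$-measurable, so they are independent by (\ref{indep}). Finally $Y'\le\sum_{z\in\cN}F_z$. Altogether, $f(0)\le\theta\max_{z\in\cN}f(z)$.

By translation invariance,
\[
f(z)\le\theta\max_{z'\in z+\cN}f(z')\qquad\text{whenever }N(v-z)>r.
\]
Each application moves $z$ by at most $r$ in the norm $N$. Starting from $z=0$, the inequality can therefore be applied at least $N(v)/r-1$ times. Hence $\EE(W_0G(0,v))^s\le f(0)\le C\theta^{N(v)/r}$.

By Jensen's inequality, $s\,\EE\log G(0,v)\le C-\log(1/\theta)N(v)/r$. Now (\ref{meanlog}) gives (\ref{lower}) on $\Z^d$. It extends to $\R^d$ by homogeneity and continuity.
\qed

\subsection{Proof of parts (i) and (ii) of Theorem \ref{main}}

Suppose that $\alpha$ is a norm. By theorem \ref{lyap}, a.s.\ for each $\delta\in(0,1)$ there is $M$ such that
\begin{equation}\label{compare}
|2D(0,x)-2\alpha(x)|\le\delta\,\alpha(x)+M\qquad\text{for all }x\in\Z^d.
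\end{equation}
By theorem \ref{local}, for large $n$, the site $x$ belongs to $R_n$ if $2D(0,x)\le\log n-C\log\log n$. It does not belong to $R_n$ if $2D(0,x)\ge\log n+C\log\log n$. With (\ref{compare}), this proves (\ref{shape}).

Theorem \ref{local} also gives, uniformly in $x$,
\[
\log(1+\ell_n(x))=(\log n-2D(0,x))^++O(\log\log n).
\]
By (\ref{compare}), both $(\log n-2D(0,x))^+$ and $(\log n-2\alpha(x))^+$ vanish when $\alpha(x)>\log n+M$. For the other $x$ they differ by at most $\delta\log n+2M$. This proves (\ref{profile}).

Suppose now that $\alpha=0$, and fix a typical environment. Let $T_r$ be the exit time from $\Lambda_r$. Let $\mathcal R_r$ and $\bar{\mathcal R}_r$ be the effective resistances between $0$ and the complement of $\Lambda_r$, for the conductances $c$ and $\bar c$ respectively. We use the basic facts on electrical networks in \cite[Chapter 2]{LP}.

Put $x_r:=(r+1,0,\dots,0)$. By Rayleigh's monotonicity principle and lemma \ref{escape},
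\[
\mathcal R_r\le\bar{\mathcal R}_r=\frac1{\bar c_0\bar P_0(T_r<\tau_0)}\le\frac1{\bar c_0\bar P_0(\tau_{x_r}<\tau_0)}\le\frac{e^{2D(0,x_r)}}{G(0,0)}=e^{o(r)}.
\]
The expected number of visits to $y$ before $T_r$ is at most $c_y\mathcal R_r$. By (\ref{tempered}) and the bound $G(0,y)^2\le G(0,0)G(y,y)$, the sum $\sum_{y\in\Lambda_r}c_y$ grows at most polynomially in $r$. So the mean of $T_r$ in this environment is $e^{o(r)}$.

By Markov's inequality and the Borel--Cantelli lemma, $\log T_r=o(r)$ a.s. Hence, for every $A>0$, $T_{\lceil A\log n\rceil}\le n$ for all large $n$. This is (ii).
\qed

\subsection{Proof of part (iii) of Theorem \ref{main}}

In both models $\EE W_e^{1/4}\le a^{1/4}$. If $2d\kappa a^{1/4}\le1/2$, then (\ref{saw}) gives
\begin{equation}\label{smalla}
\EE G(0,x)^{1/4}\le2\kappa\,(2d\kappa a^{1/4})^{|x|}.
\end{equation}
By Jensen's inequality and (\ref{meanlog}), $\alpha_a$ is then a norm.

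The semi-norms $\alpha_a$ are Lipschitz, locally uniformly in $a$. It therefore suffices to prove that $a\mapsto\alpha_a(x)$ is continuous for each $x\in\Z^d$.

We first check that the finite-volume quantities are continuous. Let $U$ be finite. By (\ref{density}) and Scheff\'e's lemma, the joint law of $\beta_U$ and of the weights of the edges that meet $U$ is weakly continuous in $a$. It is carried by the open set where $H_U>0$ and the weights are positive, and $G_U$ is continuous on this set. Lemma \ref{metric} gives the uniform integrability of $D_{\Lambda_r}(x,y)$. By (\ref{offdiag}), the variable $Y$ of lemma \ref{criterion} satisfies
\begin{equation}\label{Ymoment}
\EE Y^{1/4}\le C|Q||B|,
\end{equation}
locally uniformly in $a$. Hence $\EE D_{\Lambda_r}(x,y)$ is continuous in $a$, and so is $\theta$ when $m$, $B$ and $s$ are fixed.

\emph{Upper semicontinuity.} By (\ref{defalpha}) and lemma \ref{metric}, $\alpha_a(x)$ is the infimum of $\frac1n\EE D_{\Lambda_r}(0,nx)$ over all $n,r$ with $nx\in\Lambda_r$. It is therefore upper semicontinuous in $a$.

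\emph{Lower semicontinuity.} There is nothing to prove at a point where $\alpha_a=0$. Fix $a$ such that $\alpha=\alpha_a$ is a norm. For small $\eps>0$ and large $L$, we apply lemma \ref{criterion} with
\[
N=\alpha,\qquad B=\{x\in\Z^d;\ \alpha(x)\le L\},\qquad m=\lfloor\eps L\rfloor,\qquad s=\frac1{\eps L}.
\]
The constants below do not depend on $\eps$ or $L$. For large $L$ we have $Q\subset B$, $r\le(1+C\eps)L$ and $|\cN|\le C\eps^{-d}$.

If $y\in B$ and $\eta_B(y)>0$, then $\alpha(y)\ge L-C$. By theorem \ref{lyap}, uniformly over such $y$ and over $x\in Q$,
\[
D(x,y)\ge D(0,y)-D(0,x)\ge(1-C\eps)L-o(L)\qquad\text{a.s.}
\]
Since $G_B\le G$, it follows from (\ref{tempered}) that a.s.\ $Y\le e^{-(1-C\eps)L}$ for all large $L$.

By (\ref{Ymoment}), $\EE Y^{2s}\le(CL^{2d})^{8s}$, which tends to $1$. So the variables $Y^s$ are uniformly integrable as $L\to\infty$, and
\[
\limsup_{L\to\infty}\EE Y^s\le e^{-(1-C\eps)/\eps}.
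\]
Also $(\kappa|\partial B|)^{4s}\to1$. For small $\eps$ we obtain
\[
\liminf_{L\to\infty}\frac{\log(1/\theta)}{sr}\ge\frac{1-C\eps-\eps\log(C\eps^{-d})}{1+C\eps}.
\]
The right side tends to $1$ as $\eps\to0$. Given $b\in(0,1)$, we can therefore fix $\eps$ and $L$ such that
\begin{equation}\label{sharp}
\log(1/\theta)>b\,sr.
\end{equation}
Keep $N,B,m,s$ fixed. By the continuity of $\theta$, (\ref{sharp}) still holds for all weights $a'$ near $a$. Lemma \ref{criterion} then gives $\alpha_{a'}\ge b\,\alpha_a$.
\qed

\textbf{Proof of corollary \ref{equiv}}

If (a) holds, then (\ref{decay}) gives (b) and the last assertion. If $\alpha=0$, then $c_x\ge\bar c_x=2\beta_xG(0,x)^2=e^{o(|x|)}$, so (b) fails.

By Jensen's inequality and (\ref{meanlog}), (c) implies (a). Conversely, under (a), (\ref{sharp}) holds with $s$ as small as we wish, so we may assume that $\EE W_0^{-s}<\infty$. Lemma \ref{criterion} and the Cauchy--Schwarz inequality give (c) with exponent $s/2$.
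\qed

\section{Examples}

We now identify the shape as $a\to0$ in the two models. In this section the constants do not depend on $a$.

\subsection{Edge reinforcement: the Eden shape}

Let $(\xi_e)$ be independent exponential variables of mean $1$. Put $\xi(\sigma):=\sum_{e\in\sigma}\xi_e$, and let $T(x)$ be the infimum of $\xi(\sigma)$ over the paths from $0$ to $x$. There is a norm $\mu$ such that $T(nx)/n\to\mu(x)$ a.s.\ for all $x\in\Z^d$ \cite{Kes}. Its unit ball is the limit shape of the Eden model.

\begin{prop}\label{eden}
In model (E), there is $C=C(d)$ such that for all $a\in(0,1]$,
\[
(1-Ca)\,\mu\ \le\ a\,\alpha_a\ \le\ (1+Ca)\,\mu.
\]
In particular, as $a\to0$, the Hausdorff distance between $(2/a)K_a$ and $\{\mu\le1\}$ is $O(a)$.
\end{prop}

The Eden shape is not a Euclidean ball when $d$ is large \cite[section 8]{Kes}. In these dimensions, $K_a$ is therefore not a Euclidean ball for small $a$.

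{\bf Proof.}
By the beta--gamma identity we may write $W_e=V_ee^{-\xi_e/a}$, where the $V_e$ are independent Gamma$(1+a)$ variables, independent of $\xi$. Given $V$ and $\xi$, sample $\beta$ according to (F1).

Let $\delta:=1/(4de)$. A self-avoiding path of length $k$ satisfies $\xi(\sigma)\le\delta k$ with probability at most $(\delta k)^k/k!\le(4d)^{-k}$. At most $(2d)^k$ such paths start at $0$. Hence a.s., for all large $|x|$,
\begin{equation}\label{peierls}
|\sigma|\le\xi(\sigma)/\delta\qquad\text{for every self-avoiding path $\sigma$ from $0$ to $x$.}
\end{equation}

For an edge $e=\{y,z\}$, (F1) gives $\EE[\beta_y+\beta_z\mid\xi]\le1+4d$. Also $-\EE\log V_e\le1$. By Jensen's inequality, $\EE[t_e\mid\xi]\le\xi_e/a+C$. By lemma \ref{metric} and (\ref{peierls}), for large $|x|$,
\[
\EE[D(0,x)\mid\xi]\le\inf_\sigma\big(\xi(\sigma)/a+C|\sigma|\big)\le(1/a+C)\,T(x).
\]
Replace $x$ by $nx$ and divide by $n$. The conditional Fatou lemma gives the upper bound.

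For the lower bound, use (\ref{saw}) and $\EE V_e^{1/4}\le2$. By (\ref{peierls}), for large $|x|$,
\[
\EE[G(0,x)^{1/4}\mid\xi]\le\kappa\sum_\sigma(2\kappa)^{|\sigma|}e^{-\xi(\sigma)/(4a)}
\le\kappa\sum_\sigma(4d)^{-|\sigma|}e^{-(1/a-C)\xi(\sigma)/4}.
\]
We may assume that $1/a>C$, since the lower bound is otherwise trivial. The right side is then at most $2\kappa e^{-(1/a-C)T(x)/4}$. By Markov's inequality and the Borel--Cantelli lemma, for each fixed $x\ne0$, a.s.\ for large $n$,
\[
G(0,nx)^{1/4}\le2\kappa n^2e^{-(1/a-C)T(nx)/4}.
\]
Theorem \ref{lyap} now gives $\alpha_a(x)\ge(1/a-C)\mu(x)$.
\qed

\subsection{Vertex reinforcement: the log-gamma polymer}

In this subsection $d=2$ and $W_e=a$. Let $\Psi:=\Gamma'/\Gamma$ be the digamma function, which is negative on $(0,1/2]$. Define
\[
g_u(x):=|x_1|\Psi(u)+|x_2|\Psi(\tfrac12-u),\qquad g(x):=\sup_{0<u<1/2}g_u(x).
\]

\begin{prop}\label{loggamma}
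In model (V) with $d=2$, for every $x\in\R^2$,
\[
\alpha_a(x)=|x|\log\frac2a+g(x)+o(1)\qquad\text{as }a\to0.
\]
\end{prop}

Thus $K_a$ is an $\ell^1$ ball to first order. The correction depends on the direction: $g(1,0)=\Psi(1/2)$, whereas $g(1/2,1/2)=\Psi(1/4)$.

For $x,y\in\Z^2$, let
\[
Z(x,y):=\sum_\sigma\prod_{i=1}^{|\sigma|}\frac1{\beta_{\sigma_i}},
\]
where the sum is over the paths from $x$ to $y$ of length $|y-x|$. Let $\PP^0$ be the law under which the $\beta_x$ are independent Gamma$(1/2)$ variables. Under $\PP^0$, $Z$ is the partition function of the log-gamma polymer. By Sepp\"al\"ainen's formula for its free energy \cite[Theorem 2.4 and the moment bound that follows it]{Sep},
\begin{equation}\label{sep}
\lim_{n\to\infty}\frac1n\EE^0\log Z(0,nx)=-g(x),\qquad x\in\Z^2.
\end{equation}
That theorem concerns the points off the axes. On the axes (\ref{sep}) is immediate, since $\EE^0\log\beta_0=\Psi(1/2)$. The function $g$ is continuous on $\R^2$ \cite[section 2]{Sep}. By superadditivity, (\ref{sep}) implies
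\begin{equation}\label{sepmean}
\EE^0\log Z(x,y)\le-g(y-x).
\end{equation}

We first compare the potential with the independent one.

\begin{lemma}\label{coupling}
Let $U$ be finite and $a\le1/16$. The total variation distance between the laws of $\beta_U$ under $\PP$ and under $\PP^0$ is at most $C|U|a^{1/4}$.
\end{lemma}

{\bf Proof.}
Under $\PP^0$, the event that $\beta_x\ge\sqrt a$ for all $x\in U$ has probability at least $1-C|U|a^{1/4}$. On this event, $H_U\ge(2\sqrt a-4a)\,\mathrm{Id}\ge\sqrt a\,\mathrm{Id}$. Moreover $\frac12\langle1,H_U1\rangle\le\sum_{x\in U}\beta_x$, and $\det H_U\le\prod_{x\in U}2\beta_x$ by Hadamard's inequality. So on this event the ratio of (\ref{density}) to the density under $\PP^0$ is at least
\[
\exp\big(-\tfrac12\langle\eta_U,H_U^{-1}\eta_U\rangle\big)\ge1-8|U|a^{3/2}.
\]
The lemma follows.
\qed

{\bf Proof of proposition \ref{loggamma}.}
Put $\lambda:=\log(2/a)$.

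\emph{Upper bound.} Keeping only the shortest paths in (\ref{qq}) gives
\[
D(0,y)\le\lambda|y|-\log Z(0,y)-\tfrac12\log(\beta_y/\beta_0).
\]
By (\ref{defalpha}), $\alpha_a(x)-\lambda|x|\le-\frac1n\EE\log Z(0,nx)$ for $x\in\Z^2$ and $n\ge1$.

The variables $\log\beta_z$ are uniformly integrable as $a\to0$, because $\EE[2\beta_z]=1+4a$ and $\EE(2\beta_z)^{-1/4}\le\kappa$. By lemma \ref{coupling}, $\EE\log Z(0,nx)\to\EE^0\log Z(0,nx)$ for fixed $n$. Letting $n\to\infty$ and using (\ref{sep}), we get
\[
\limsup_{a\to0}\,(\alpha_a(x)-\lambda|x|)\le g(x),\qquad x\in\Z^2.
\]
On each closed quadrant, $x\mapsto\alpha_a(x)-\lambda|x|$ is convex and positively homogeneous. Every point of the quadrant is a convex combination of nearby rational points of the quadrant. Since $g$ is continuous, the bound extends to $\R^2$.

\emph{Lower bound.} Fix $u\in(0,1/2)$. The constants may now depend on $u$, and $a$ is taken small. We apply lemma \ref{criterion} with
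\[
N(x)=\lambda|x|+g_u(x),\quad L=\lambda^{5/4},\quad B=\{x\in\Z^2;\ N(x)\le\lambda L\},\quad m=1,\quad s=\frac{(\log L)^2}L.
\]
Here $N$ is a weighted $\ell^1$ norm, and $(\lambda-C)|x|\le N(x)\le\lambda|x|$. Hence $B\subset\Lambda_{2L}$, $r\le\lambda(L+2)$ and $|B|+|\partial B|+|\cN|\le CL^2$.

Let $I$ be the set of points of $B$ with a neighbour outside $B$. For $y\in I$ we have $N(y)\ge\lambda(L-1)$, and so $|y|\ge L-1$. Since $W_0\,\eta_B(y)\le16a^2\le e^{-\lambda}$,
\begin{equation}\label{Yhat}
\widehat Y:=e^{\lambda L}\,Y\le e^{\lambda(L-1)}\sum_{y\in I}G_B(0,y).
\end{equation}
By (\ref{smalla}),
\begin{equation}\label{rough}
\EE\widehat Y^{1/4}\le e^{CL}.
\end{equation}

Let $\A$ be the event that
\begin{equation}\label{good}
\frac{Z(x,y)}{2\beta_x}\le\exp\big(-g_u(y-x)+L^{2/3}\big)\qquad\text{for all }x,y\in\Lambda_{2L}.
\end{equation}
We claim that
\begin{equation}\label{bad}
\PP(\A^c)\le e^{-A/4},\qquad A:=(\log L)^3.
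\end{equation}
Under $\PP^0$, truncate each $\log\beta_z$, $z\in\Lambda_{2L}$, to the interval $[-A,A]$, and let $\widetilde Z$ be the resulting partition function. The probability that some variable is changed is at most $CL^2e^{-A/2}$. The same bound holds for $\EE^0|\log\widetilde Z(x,y)-\log Z(x,y)|$, since the difference is at most the sum of the changes. By (\ref{sepmean}), $\EE^0\log\widetilde Z(x,y)\le-g_u(y-x)+1$.

The variable $\log\widetilde Z(x,y)$ is a function of the potential on the layers $\{z;|z-x|=i\}$, $1\le i\le8L$. These layers are independent, and changing one of them changes $\log\widetilde Z(x,y)$ by at most $2A$. By the bounded differences inequality, it exceeds its mean by $L^{2/3}/2$ with probability at most $\exp(-cL^{1/3}/A^2)$. When no variable is changed we also have $1/(2\beta_x)\le e^A$. A union bound over $x,y$ gives $\PP^0(\A^c)\le e^{-A/3}$. By lemma \ref{coupling}, passing to $\PP$ adds at most $CL^2\exp(-L^{4/5}/4)$. This proves (\ref{bad}).

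We next bound $G_B(0,y)$ on $\A$. Choose a closed quadrant that contains $y$. Call the two unit steps that generate it forward, and the other two backward. A path in $B$ from $0$ to $y$ with $j$ backward steps consists of these steps and of $j+1$ forward segments, possibly of length zero. There are at most $(2|B|)^j$ choices for the sequence of backward steps, and each such step contributes a factor $a$ to the weight.

This sequence determines the endpoints of the forward segments. By (\ref{good}), the forward segments from $x$ to $x+\Delta$ have total weight at most
\[
e^{-\lambda|\Delta|}\,\frac{Z(x,x+\Delta)}{2\beta_x}\le e^{-N(\Delta)+L^{2/3}}.
\]
The displacements $\Delta_0,\dots,\Delta_j$ add up to $y$ plus $j$ forward unit vectors. Since $N$ is additive on the quadrant, $\sum_iN(\Delta_i)\ge N(y)$. As $L^{2/3}=\lambda^{5/6}=o(\lambda)$, we obtain
\[
G_B(0,y)\le e^{-N(y)+L^{2/3}}\sum_{j\ge0}\big(2a|B|e^{L^{2/3}}\big)^j\le2e^{-N(y)+L^{2/3}}.
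\]
By (\ref{Yhat}), $\widehat Y\le e^{2L^{2/3}}$ on $\A$.

On $\A^c$ we use the Cauchy--Schwarz and Jensen inequalities, with (\ref{rough}) and (\ref{bad}). This gives
\[
\EE\widehat Y^s\le e^{2sL^{2/3}}+\PP(\A^c)^{1/2}\big(\EE\widehat Y^{1/4}\big)^{4s}
\le e^{2sL^{2/3}}+e^{-A/8+C(\log L)^2}\le2.
\]
Therefore $\log(1/\theta)\ge s\lambda L-C\log L>0$, and
\[
\frac{\log(1/\theta)}{sr}\ge\frac{\lambda L-CL/\log L}{\lambda(L+2)}=1-o(1/\lambda).
\]
By lemma \ref{criterion}, $\alpha_a(x)\ge\lambda|x|+g_u(x)-o(1)$. Taking the supremum over $u$ completes the proof.
\qed

\end{document}
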